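\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{The maximum of Ginzburg-Landau fields around a limit shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic law of the largest deviation from the mean of a
two-dimensional Ginzburg-Landau field with uniformly convex potential and
arbitrary smooth macroscopic boundary data. It is governed by the softest points
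of the limit shape, where the Hessian determinant of the surface tension is
smallest. Affine data give a randomly shifted Gumbel law. A nondegenerate softest
point in the interior destroys tightness, and the maximum is then Gaussian on the
scale $\sqrt{\log\log N}$. One on the boundary gives a pure Gumbel law.
\end{abstract}
\maketitle

\section{Introduction and main results}

Fix a potential $V\in C^2(\R)$, not necessarily even, such that $V''$ is Lipschitz
and $0<c_-\le V''\le c_+<\infty$. Let $D\subset\R^2$ be a bounded open convex set
containing $0$, and let $f\in C^2(\R^2)$. Our standing assumption is that
\begin{equation}\label{e:ass}
f\text{ is affine,}\qquad\text{or}\qquad\partial D\text{ is $C^2$ with positive curvature.}
\end{equation}
Put $D_N=ND\cap\Z^2$ and $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$. The Ginzburg-Landau
field $\phi$ equals $Nf(\cdot/N)$ outside $D_N$, and on $D_N$ it has density
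proportional to
\[
\exp\Big(-\sum_{x,i}V(\nabla_i\phi(x))\Big),
\]
the sum being over the edges that touch $D_N$. We study
\[
M_N:=\max_{x\in D_N}\big(\phi(x)-\E\phi(x)\big),\qquad\text{and write}\qquad
m_N:=2\log N-\tfrac34\log\log N .
\]

Let $\sigma(\xi)$ be the surface tension, that is, the free energy per site on a
large torus at slope $\xi\in\R^2$ \cite{FS}. It is uniformly convex with H\"older
continuous Hessian (see \cite{AW}, or Lemma \ref{l:lclt}). The limit shape
$\bar u\in C^{1,\alpha}(\bar D)$ minimizes $\int_D\sigma(\nabla\bar u)$ subject to
$\bar u=f$ on $\partial D$. Set
\[
A(\xi)=\nabla^2\sigma(\xi),\qquad g(\xi)=\frac1{2\pi\sqrt{\det A(\xi)}},
\]
and for $x\in\bar D$ set $\xi_x=\nabla\bar u(x)$, $A_x=A(\xi_x)$, $g_x=g(\xi_x)$.
Near $Nx$ the field is log-correlated with variance about $g_x\log N$. We call $x$
a \emph{softest point} if $g_x=g_*:=\max_{\bar D}g_x$.

For even $V$, a square $D$ and $f=0$, Schweiger, Wu and Zeitouni \cite{SWZ} proved
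that $M_N-\sqrt{g_*}\,m_N$ is tight, and they conjectured a randomly shifted Gumbel
limit, as for the discrete Gaussian free field (DGFF). For the DGFF the boundary
data have no effect on $M_N$. For an anharmonic potential they do, because $g_x$
then varies. Only the region where $g_*-g_x=O(1/\log N)$ competes for the maximum,
and we will see that its geometry decides the centering, the size of the
fluctuations and the limit law.

\subsection{Main results}
Let $p^D_s$ be the Dirichlet heat kernel of $\nabla\cdot A_x\nabla$ in $D$. With $B$
a space-time white noise, define for $k\ge0$
\begin{equation}\label{e:X}
X_k(x)=\sqrt2\int_{e^{-2k}}^\infty\int_Dp^D_s(x,y)\,B(ds,dy).
\end{equation}
This is the Gaussian free field of that operator, smoothed at scale $e^{-k}$. Put
\[
\rho_k(x)=2k-\frac{X_k(x)}{\sqrt{g_x}},\qquad
W_k(dx)=e^{2X_k(x)/\sqrt{g_x}-2k}dx,\qquad Z_k(dx)=\rho_k(x)_+W_k(dx).
\]
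The first theorem covers all boundary data, whatever the set of softest points.

\begin{theorem}\label{t:main}
There is a continuous function $\kappa\colon\R^2\to(0,\infty)$, depending only on
$V$, with the following property. Assume \eqref{e:ass}, fix $\theta\in(0,\frac1{10}]$,
let $K=(\log N)^\theta$ and
\[
\Lambda_N(u)=\int_D\kappa(\xi_x)\exp\Big(-2\Big(\frac u{\sqrt{g_x}}-m_N\Big)\Big)Z_K(dx).
\]
Then
\begin{equation}\label{e:main}
\lim_{N\to\infty}\ \sup_{u\in\R}\big|\PP(M_N\le u)-\E e^{-\Lambda_N(u)}\big|=0 .
\end{equation}
Moreover, $(M_N-2\sqrt{g_*}\log N)/\log\log N$ is tight.
\end{theorem}

The second theorem evaluates this formula. We write $d(x)=\dist(x,\partial D)$, and
$\asymp$ for comparability up to positive constants.

\begin{theorem}\label{t:laws}
Assume \eqref{e:ass}.
\begin{itemize}
\item[(a)] Let $f$ be affine with slope $\xi$. Then $Z_k(D)$ converges in probability
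to a variable $Z\in(0,\infty)$, and for all $y\in\R$
\[
\PP\big(M_N\le\sqrt{g_*}\,(m_N+y)\big)\to\E\exp\big(-\kappa(\xi)Ze^{-2y}\big).
\]
\item[(b)] Suppose that $g_*-g_x\asymp|x-x_0|^2$ on $D$ for some $x_0\in D$. Then
\[
\frac{M_N-\sqrt{g_*}\,(2\log N-\frac74\log\log N)}{\sqrt{\frac12g_*\log\log N}}
\]
converges in law to a standard Gaussian. In particular no deterministic centering
makes $M_N$ tight.
\item[(c)] Suppose that $g_*-g_x\asymp d(x)+|x-x_0|^2$ on $D$ for some
$x_0\in\partial D$. Then there are constants
\[
b_N=2\log N-\tfrac52\log\log N+\tfrac12\log\log\log N+O(1)
\]
such that $\PP(M_N\le\sqrt{g_*}\,(b_N+y))\to\exp(-e^{-2y})$ for all $y\in\R$.
\end{itemize}
\end{theorem}

The hypotheses of (b) and (c) describe the two ways in which a smooth function on
$\bar D$ can have a unique nondegenerate maximum. Both occur, and they do so for
arbitrarily small perturbations of affine data.

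\begin{theorem}\label{t:ex}
Let $V(t)=t^2/2+\lambda\cos t$, let $D$ be the unit disc and
$f(x)=\xi\cdot x+\eps x_1x_2$. If $\lambda>0$ and then $\eps>0$ are small enough,
the hypothesis of {\rm(b)} holds for $\xi=0$, and that of {\rm(c)} holds for
$\xi=(\pi/2,0)$.
\end{theorem}

\subsection{Earlier work}
Surface tension and limit shapes go back to \cite{FS,DGI}. Convergence to the
Gaussian free field at constant slope was proved in \cite{NS,GOS,Mi}. Quantitative
homogenization for the model was developed in \cite{AW,AD}, and \cite{AD} includes a
large-scale $C^{1,\alpha}$ theory. Several lemmas in Sections \ref{s:tools} and
\ref{s:gauss} are close in spirit to these two papers; we prove them in the form that
we need.

With zero boundary data, the first order of the maximum was found in \cite{BW} and
tightness in \cite{SWZ}. The conjecture of \cite{SWZ} is the case $f=0$ of Theorem
\ref{t:laws}(a). (Each edge is counted twice there, which replaces $V$ by $2V$.) Our
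main concern is non-affine data, for which we know of no earlier result on $M_N$, even
to first order.

For Gaussian fields with a constant coefficient in front of the logarithm, convergence
of the maximum is due to \cite{BDZ,DRZ}. We borrow from \cite{Ai,BDZ} the plan of
combining a sharp tail for a fine field with conditioning on a coarse field.
Coefficients that depend on the \emph{scale} are studied in \cite{AO,FH}; here the
coefficient depends on the \emph{position}. Localization at a point of maximal variance
is classical for rare excursions of Gaussian processes \cite{Pi}. In dimer models
$\det\nabla^2\sigma$ is constant \cite{KOS}, so the mechanism behind (b) and (c) is
absent there.

\subsection{Outline of the proof}
We realize $\phi$ through its Langevin dynamics. The Clark-Ocone formula then writes
$\phi(x)-\E\phi(x)$ as a stochastic integral of a conditional heat kernel in the
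environment $V''(\nabla\phi)$. The mean $\E\phi$, which we know only roughly, is thus
removed exactly, and different scales use independent parts of the noise. In Section
\ref{s:tools} we show that the environment is locally in equilibrium at the slope of
the limit shape. In Section \ref{s:gauss} we homogenize the kernel. The outcome is that
in the bulk, up to a uniformly small error, $\phi-\E\phi$ is the sum of $X_K$ and an
independent non-Gaussian fine field, whose law depends only on the local slope.

Section \ref{s:tail} finds the right tail of the maximum of the fine field, uniformly
in the slope. We use the Gaussian approximation only between scales $R$ and $L$ with
$\log R$ a power of $\log L$. There it holds at all points at once, so no failed
coupling has to be tracked. This gives a linear relation between the tails at $R$ and
at $L$, which almost conserves one integral of the tail. The limit of that integral
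defines $\kappa$. Section \ref{s:law} proves Theorem \ref{t:main} by a Poisson
approximation, and Section \ref{s:three} deduces the other two theorems.

\subsection{A conjecture}
We treat only the value of the maximum, and leave the following open.

\begin{conjecture}
In all three cases of Theorem \ref{t:laws}, the heights of the near-maxima of
$\phi-\E\phi$, measured from $M_N$, converge to a decorated Poisson process of
intensity $e^{-2y/\sqrt{g_*}}dy$ seen from its top. The decoration depends only on $V$
and on the slope at the softest points.
\end{conjecture}

\section{Set-up and important tools}\label{s:tools}

\subsection{Notation}
Let $n=\log N$, $Q_r(x)=x+[-r,r]^2$, $d_N(x)=1+Nd(x/N)$ and $\bar s=s\vee1$. Lattice
functions are identified with functions that are constant on unit cells. The constants
$c,C>0$ vary from line to line and may depend on $V,D,f,\theta$. Those that concern a
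fixed slope $\xi$ do not depend on $\xi$. The H\"older exponent $\alpha\in(0,1)$ is
fixed and small enough. The symbols $o_P$ and $O_P$ refer to convergence and
boundedness in probability.

We write $Y\prec b$ if $\|Y\|_{L^p}\le Cp^Cb$ for all $p\ge2$. This implies
$\PP(|Y|>\lambda b)\le Ce^{-c\lambda^c}$, and the maximum of $M\ge2$ such variables is
$\prec b\log^CM$.

\subsection{Langevin dynamics and heat kernel bounds}
Let $B$ be a white noise on $\R\times\R^2$. Integrating it over unit cells gives
independent Brownian motions $B_t(y)$, $y\in\Z^2$. The Langevin equation is
\begin{equation}\label{e:lang}
d\phi_t(y)=-\nabla^*\cdot V'(\nabla\phi_t)(y)\,dt+\sqrt2\,dB_t(y),
\end{equation}
where $\nabla^*$ is the adjoint of $\nabla$ and $V'$ acts on each component. We take
$\phi=\phi_0$, where $\phi_t$ is the stationary solution in $D_N$ with our boundary
values. It is reversible. Write $\mu=\E\phi$.

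As in \cite{FS}, the difference of two solutions with the same noise solves
\begin{equation}\label{e:lin}
\partial_tv=-\nabla^*\cdot a\nabla v
\end{equation}
for an \emph{environment} $a$, that is, time-dependent conductances in $[c_-,c_+]$.
Given an environment, let $P_s(x,y)$ be the value at $(0,x)$ of the solution started at
time $-s$ from $\mathbf 1_y$. It is the law at time $s$ of a random walk from $x$ that
runs backwards through the environment.

\begin{lemma}[Nash-Aronson estimates; {\cite[Appendix B]{GOS}, \cite[Section 4]{DD}}]
\label{l:nash}
In every environment $P_s(x,y)\le C\bar s^{-1}e^{-c|x-y|/\sqrt{\bar s}}$, and the walk
leaves $Q_r(x)$ by time $s$ with probability at most $Ce^{-cr/\sqrt{\bar s}}$. If $v$
solves \eqref{e:lin} in $[-r^2,0]\times Q_r(z)$, then on $[-r^2/4,0]\times Q_{r/2}(z)$
\[
|v_t(x)-v_{t'}(x')|\le C\big((|x-x'|+|t-t'|^{1/2})/r\big)^\alpha\osc v .
\]
\end{lemma}

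The same bounds hold up to the boundary for solutions in $D_N$ that vanish outside
$D_N$. Indeed, the complement of $D$ contains a half-plane through each boundary point,
so the near-diagonal lower bound in these references gives the usual decay of
oscillation there. Together with the Poincar\'e inequality this shows that the killed
kernel satisfies
\begin{equation}\label{e:killed}
\|P_s(x,\cdot)\|_2^2\le\sup_yP_s(x,y)\le
C\bar s^{-1}\min\big(1,(d_N(x)/\sqrt s)^\alpha,e^{-cs/N^2}\big).
\end{equation}
Heat kernels are thus H\"older continuous in all variables and have exponential tails.
So for a difference of two of them, or of their expectations, the norms $\|\cdot\|_1$,
$\bar s^{1/2}\|\cdot\|_2$ and $\bar s\|\cdot\|_\infty$ are bounded by positive powers of
one another. We switch between these norms freely.

\begin{lemma}\label{l:stab}
Let $0<\eps<1/2$ and $r=\sqrt{\bar s}\log(1/\eps)$. Suppose that two environments differ
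by at most $\eps$ on $[-(1-\eps)s,0]\times Q_r(x)$, and that there is no killing in
$Q_r(x)$. Then $\|P_s(x,\cdot)-P'_s(x,\cdot)\|_1\le C\eps^c$.
\end{lemma}
\begin{proof}
Changes outside $Q_r(x)$ cost at most the exit probability $C\eps^c$. Replacing $s$ by
$(1-\eps)s$ costs $C\min(\eps s,(\eps+1/s)^c)\le C\eps^{c'}$. So we may assume
$|a-a'|\le\eps$ everywhere. The energy estimate then gives
$\|P_s-P_s'\|_{\ell^2\to\ell^2}\le C\eps$. Average the starting point over
$Q_{\eps^{1/4}\sqrt s}(x)$. The averaged kernels differ by at most
$C\eps^{3/4}\bar s^{-1/2}$ in $\ell^2$, and by H\"older continuity the averaging changes
each kernel by at most $C\eps^c\bar s^{-1/2}$.
\end{proof}

Lemmas \ref{l:nash} and \ref{l:stab} and the bound \eqref{e:killed} also hold for
continuum operators in divergence form.

\subsection{The Clark-Ocone representation}
In stochastic integrals $B(ds,dy)$ denotes the noise at time $-s$, and $\mathcal F_s$ is
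generated by the noise before time $-s$. For a random kernel $h$ and an interval $J$ put
\[
\I_J(h)=\sqrt2\int_J\int\E[h_s(y)\mid\mathcal F_s]\,B(ds,dy).
\]
The inequalities of Burkholder-Davis-Gundy, Jensen and Minkowski give
\begin{equation}\label{e:bdg}
\|h_s\|_2\prec b_s\ \text{ for }s\in J\quad\Longrightarrow\quad
\I_J(h)\prec\Big(\int_Jb_s^2\,ds\Big)^{1/2}.
\end{equation}
Differentiating \eqref{e:lang} shows that the Malliavin derivative of $\phi(x)$ is
$\sqrt2P_s(x,y)$, where $P$ is the killed kernel in the environment
$V''(\nabla\phi_t)$. So by the Clark-Ocone formula \cite[Section 1.3]{Nu},
\begin{equation}\label{e:co}
\phi(x)-\mu(x)=\I_{[0,\infty)}(P(x,\cdot)).
\end{equation}
By \eqref{e:killed} this is $\prec\sqrt n$. The drift in \eqref{e:lang} is Lipschitz and
has mean zero, so the same bound holds for the supremum over a unit time interval. Hence
\begin{equation}\label{e:sup}
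\sup_{-N^5\le t\le0}\ \max_x|\phi_t(x)-\mu(x)|\prec n^C.
\end{equation}

For $R\ge3$, the \emph{reference process} $\phi^{\xi,R}$ based at $(t,x)$ starts at time
$t-R^2$ from $y\mapsto\xi\cdot y$. It solves \eqref{e:lang} driven by the periodic
extension of the Brownian motions in $Q_{R\log^2R}(x)$. This is a finite system on a
torus, and by translation invariance its mean is $\xi\cdot y$. The analogue of
\eqref{e:co} holds, so the supremum of $|\phi^{\xi,R}-\xi\cdot y|$ up to time $t$ is
$\prec\log^CR$. With base point $(0,x)$, define the \emph{fine field}
\[
\chi_R^\xi(x)=\phi^{\xi,R}_0(x)-\xi\cdot x .
\]
It is centered and stationary in $x$, and $\chi^\xi_R(x)$ depends only on the Brownian
increments in $[-R^2,0]\times Q_{R\log^2R}(x)$. The Euler scheme for \eqref{e:lang} with
a small step is increasing in these increments. By Harris' inequality the variables
$\chi^\xi_R(x)$, for all $x$ and $\xi$, are therefore positively associated.

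\subsection{Local equilibrium}

\begin{lemma}\label{l:eq}
For each $\xi$ there is a space-time stationary function $\eta^\xi_t(x)\in\R^2$ of the
noise with the following property. If $\tilde\phi$ solves \eqref{e:lang} in
$[t-r^2,t]\times Q_r(x)$, $r\ge3$, and the oscillation of $\tilde\phi-\xi\cdot y$ there
is $\prec H$, then
\begin{equation}\label{e:eq}
\sup_{t-1\le t'\le t}|\nabla\tilde\phi_{t'}(x)-\eta^\xi_{t'}(x)|\prec(1+H)r^{-c}.
\end{equation}
The process $\eta^\xi$ is reversible and $\E V'(\eta^\xi_t(x))=\nabla\sigma(\xi)$. For
$|\xi-\xi'|\le1/3$ we have $|\eta^\xi-\eta^{\xi'}|\prec|\xi-\xi'|^c$, uniformly on unit
time intervals.
\end{lemma}
\begin{proof}
By Lemma \ref{l:nash}, the gradients at $x$ of two such solutions differ by
$\prec Hr^{-\alpha}$ on $[t-1,t]$. Applied to the reference processes with $R=2^j$, this
shows that their gradients converge at rate $j^C2^{-\alpha j}$, and that the limit
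$\eta^\xi$ does not depend on the base point. This gives \eqref{e:eq}. For the continuity
in $\xi$ take $\tilde\phi=\phi^{\xi',r}$ with $r=|\xi-\xi'|^{-1}$.

Finally, take for $\tilde\phi$ the dynamics on a torus of side $3r$, started from the
Gibbs measure with slope $\xi$. Its spatial average is a Brownian motion of variance
$O(1)$ over time $r^2$. So the Brascamp-Lieb inequality allows $H=\log^Cr$. Its gradient
is reversible, and $\E V'(\nabla\tilde\phi)$ is the $\xi$-gradient of the free energy per
site. Let $r\to\infty$, noting that \eqref{e:eq} is uniform in $\xi$.
\end{proof}

\begin{lemma}\label{l:slope}
For $x\in D_N$ we have
$\sup_{-1\le t\le0}|\nabla\phi_t(x)-\eta_t^{\xi_{x/N}}(x)|\prec n^Cd_N(x)^{-c}$.
\end{lemma}
\begin{proof}
\emph{Step 1: Affine barriers.}
Let $l$ be affine with bounded slope and $l\ge f$ on $\partial D$. Compare $\phi$ with
$Nl(0)+\phi^{\nabla l,N^2}$. The maximum principle and \eqref{e:sup} give
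$\mu\le Nl(\cdot/N)+n^C$, since the initial data at time $-N^4$ are forgotten by
\eqref{e:killed}. The same holds from below. For affine $f$ the lemma now follows from
\eqref{e:sup} and \eqref{e:eq}. Otherwise \eqref{e:ass} implies the bounded slope
condition: at each point of $\partial D$, such affine functions touch $f|_{\partial D}$
from above and from below. So $|\nabla\mu|\le n^C$ within bounded distance of the
boundary.

\emph{Step 2: Regularity of the mean.}
Let $\phi'$ be the stationary solution in $D_N-e_i$, with the translated boundary values
and the same noise $B$. Then $v=\phi'-\phi$ has mean $\nabla_i\mu$. It solves
\eqref{e:lin} in $D_N\cap(D_N-e_i)$ with boundary values $\prec n^C$. The maximum
principle and Lemma \ref{l:nash} give
\begin{equation}\label{e:mu}
|\nabla\mu|\le n^C,\qquad|\nabla\mu(x)-\nabla\mu(y)|\le n^C(|x-y|/d_N(x))^\alpha .
\end{equation}
Thus $\mu$ is within $n^C$ of an affine function of slope $\nabla\mu(x)$ on $Q_r(x)$,
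where $r=d_N(x)^{\alpha/2}$. By \eqref{e:eq} the lemma holds with $\nabla\mu(x)$ in place
of $\xi_{x/N}$. It remains to show that these slopes differ by at most $n^Cd_N(x)^{-c}$.

\emph{Step 3: Identification of the slope.}
The flux $F=\E V'(\nabla\phi)$ satisfies $\nabla^*\cdot F=0$ in $D_N$, and by Step 2
$F=\nabla\sigma(\nabla\mu)+O(n^Cd_N^{-c})$. Interpolate $\mu$ affinely on triangles, and
interpolate $F_i$ linearly in the $i$th coordinate on each cell. The interpolated flux is
divergence free in $\Omega=N'D$ for a suitable $N'=N-O(1)$. After a correction in a layer
of bounded width, $\mu$ equals $N'f(\cdot/N')$ on $\partial\Omega$. By \eqref{e:mu}, the
Lipschitz bound and the relation between $F$ and $\nabla\mu$ survive these changes.

For $r\ge1$ let $v_r$ solve $\nabla\cdot\nabla\sigma(\nabla v_r)=0$ in
$\Omega\cap Q_r(x)$, with boundary values $\mu$. Test both equations with $\mu-v_r$. By
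uniform convexity, the root mean square of $\nabla\mu-\nabla v_r$ on this set is at most
$n^Cr^{-c}$. We use the $C^{1,\alpha}$ estimate up to the boundary for uniformly elliptic
equations of this form \cite{GG,Li}: the $\alpha$-H\"older seminorm of $\nabla v_r$ on
$\Omega\cap Q_{r/2}(x)$ is at most $Cr^{-\alpha}$ times one plus the root mean square of
$\nabla v_r$. Here this is at most $n^Cr^{-\alpha}$. Interpolating between the two bounds,
\[
|\nabla v_r(x)-\nabla v_{r/2}(x)|\le n^Cr^{-c}.
\]
In the same way, \eqref{e:mu} gives $|\nabla v_r(x)-\nabla\mu(x)|\le n^Cr^{-c}$ for
$r=d_N(x)/2$. For $r\ge CN$ we have $\nabla v_r(x)=\xi_{x/N'}=\xi_{x/N}+O(N^{-\alpha})$.
Summing over dyadic $r$ completes the proof.
\end{proof}

\subsection{A barrier estimate}

\begin{lemma}\label{l:barrier}
Let $Y_j(x)$ be a continuous centered Gaussian field, indexed by $j\in[0,J]$ and $x$ in a
subset of the unit square. Assume $\Var Y_j(x)\le j+C_1$, and
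$\E|Y_j(x)-Y_{j'}(x')|^2\le C_1\delta^\alpha$ whenever $\delta:=|j-j'|+e^j|x-x'|\le10$.
Then for all $a\in\R$,
\[
\PP\big(\exists j,x\colon Y_j(x)>2j+\log(1+j)+a\big)\le C(C_1)e^{-2a}.
\]
\end{lemma}
\begin{proof}
For $i\in\mathbb N_0$ let $Y^*$ be the supremum of $Y$ over $[i,i+1]$ times a square of
side $e^{-i}$. Dudley's bound gives $\E Y^*\le C$, so $\E e^{2Y^*}\le Ce^{2i}$ by Gaussian
concentration. By Markov's inequality, the $Ce^{2i}$ squares together contribute at most
$Ce^{-2a}(1+i)^{-2}$.
\end{proof}

\section{Gaussian approximation}\label{s:gauss}

\subsection{Homogenization at a fixed slope}

\begin{lemma}\label{l:self}
Let $\xi(x)$, $x\in\Z^2$, be arbitrary deterministic slopes. In the environment
$V''(\eta^{\xi(x)}_t(x))$ we have $\|P_s(x,\cdot)-\E P_s(x,\cdot)\|_1\prec s^{-c}$ for
$s\ge1$.
\end{lemma}
\begin{proof}
We may take $s$ large. For $t\in(j-1,j]$, $j\in\Z$, replace $\eta_t^{\xi(z)}(z)$ by the
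gradient of the reference process based at $(j,z)$ with $R=s^{1/20}$. By Lemmas
\ref{l:eq} and \ref{l:stab} this costs $\prec s^{-c}$. Divide space-time into cells of
width $r=s^{1/10}$ and duration $r^2$. The noise in a cell now affects the environment
only in that cell and its neighbours, whose union we call $U$.

Let $b=s^{0.49}$, and let $G$ be the sum of $P_s(x',y')$ over $x'\in Q_b(x)$ and
$y'\in Q_b(y)$. Changing the noise in one cell changes $G$ by at most
$C\|\nabla u\|_{L^2(U)}\|\nabla v\|_{L^2(U)}$. Here $u$ is the forward solution from
$\mathbf 1_{Q_b(y)}$ in the original environment, and $v$ is the backward solution from
$\mathbf 1_{Q_b(x)}$ in the changed one. Since $0\le v\le1$, Caccioppoli's inequality
gives $\|\nabla v\|_{L^2(U)}\le Cr$. So the squares of the largest possible changes sum to
at most $Cr^2\int\|\nabla u_t\|_2^2dt\le Cr^2b^2$, for every realization. By
\cite[Theorem 6.7]{BLM}, such a bound implies sub-Gaussian concentration, and
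$G-\E G\prec rb$. By H\"older continuity, $G$ divided by the number of its terms is
$P_s(x,y)+O(s^{-1-c})$. As $rb^{-3}=s^{-1.37}$, the claim follows.
\end{proof}

Let $p^\xi_s$ be the centered Gaussian density on $\R^2$ with covariance $2sA(\xi)$, and
let $P^\xi$ be the kernel of the environment $V''(\eta^\xi)$.

\begin{lemma}\label{l:lclt}
The function $\sigma$ is $C^2$, its Hessian $A$ is uniformly elliptic and H\"older
continuous, and $\sqrt s\,\|P^\xi_s(x,\cdot)-p^\xi_s(\cdot-x)\|_2\prec s^{-c}$ for
$s\ge1$.
\end{lemma}
\begin{proof}
Let $q_s=\E P_s^\xi(0,\cdot)$. It is even, by reversibility and stationarity. Write its
covariance as $2sA^{(s)}$. By Lemma \ref{l:nash} the matrices $A^{(s)}$ are uniformly
elliptic for large $s$. Factor $P^\xi_{js}$ into $j$ kernels, and replace these by their
means one at a time, from the left. Lemma \ref{l:self} gives
$\|q_{js}-q_s^{*j}\|_1\le Cjs^{-c}$. Take $j\asymp s^\delta$ with $\delta=c/2$. A Taylor
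expansion of the Fourier transform then gives
\[
\hat q_{js}(z/\sqrt{js})=e^{-z\cdot A^{(s)}z}+O\big((1+|z|^4)s^{-\delta}\big).
\]
Smooth at scale $s^{-\delta/10}\sqrt{js}$, invert the transform, and use H\"older
continuity in space and time. We find that for $s^{1+\delta}\le T\le2s^{1+\delta}$, the
function $q_T$ is within $Cs^{-c}$ in $L^1$ of the Gaussian with covariance $2TA^{(s)}$.
These ranges of $T$ overlap, so $|A^{(s)}-A^{(s')}|\le Cs^{-c}$ for $s\le s'\le1.1s$.
Hence $A^{(s)}$ converges at a polynomial rate. With Lemma \ref{l:self}, this proves the
kernel estimate for some matrix $\tilde A(\xi)$. Lemmas \ref{l:eq} and \ref{l:stab} at
time $s=|\xi-\xi'|^{-1}$ show that $\tilde A$ is H\"older continuous.

To identify $\tilde A$, fix a vector $e$. Consider $\phi^{\xi,R}$ based at the origin and
its periodic environment $a$. The derivative $v$ of $\phi^{\xi,R}$ in $\xi$ in the
direction $e$ solves \eqref{e:lin} with initial value $e\cdot y$. Let $\Pi_t$ be the
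solution operator of \eqref{e:lin} from time $-R^2$ to time $t$, and let
$S_t(y)=\sum_z\Pi_t(y,z)(e\cdot(z-y))^2$. Summation by parts over one period gives
\[
\tfrac d{dt}\E S_t(0)=2\E[e\cdot a\nabla v_t(0)]
=2\,\partial_e\E[e\cdot V'(\nabla\phi_t^{\xi,R}(0))].
\]
Average over $t\in[-R^2,0]$ and let $R\to\infty$. By Lemmas \ref{l:eq} and \ref{l:stab}
the left side tends to $2e\cdot\tilde A(\xi)e$, uniformly in $\xi$. The average of the
last expectation tends to $e\cdot\nabla\sigma(\xi)$. So $\nabla^2\sigma=\tilde A$.
\end{proof}

\subsection{Homogenization along the limit shape}
From now on $P$ is the kernel in \eqref{e:co}. Let $1\le s\le d_N(x)^2$. Within distance
$\frac14(\sqrt s\,d_N(x))^{1/2}$ of $x$, Lemmas \ref{l:slope} and \ref{l:eq} compare the
environment with $V''(\eta^{\xi_{x/N}})$. So Lemmas \ref{l:stab} and \ref{l:lclt} give
\begin{equation}\label{e:local}
\sqrt s\,\|P_s(x,\cdot)-p_s^{\xi_{x/N}}(\cdot-x)\|_2\prec
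n^C\big(s^{-c}+(\sqrt s/d_N(x))^c\big).
\end{equation}
In the continuum, Lemma \ref{l:stab} and the gradient estimate for H\"older coefficients
give
\begin{equation}\label{e:cont}
\sqrt s\,\|p^D_s(x,\cdot)-p_s^{\xi_x}(\cdot-x)\|_2\le C(\sqrt s/d(x))^c,\qquad
\|\nabla_xp^D_s(x,\cdot)\|_2\le C/s .
\end{equation}
We also use the following Schauder bounds for $s\ge h$, with $h$ small. The function
$p_s^D(x,\cdot)$ and its first two time derivatives are $h^{-C}$-Lipschitz on $\bar D$. At
distance $\beta$ from $\partial D$, their gradients have $\alpha$-H\"older seminorm at
most $h^{-C}\beta^{-\alpha}$. (For affine $f$ the coefficients are constant, and
half-plane barriers replace the smoothness of $\partial D$.)

\begin{lemma}\label{l:macro}
Rescale space by $N$ and time by $N^2$, and regard $P$ as a density. Then
$|P_T(x,y)-p^D_T(x,y)|\prec N^{-c}$ for all $x,y$ and $e^{-2K}\le T\le n^2$.
\end{lemma}
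\begin{proof}
Let $\delta=N^{-c_0/2}$, $\beta=\delta^{1/4}$ and $h=\delta^{c_1}$, with small constants
$c_0,c_1$. Note that $n$ and $T^{\pm1}$ are $N^{o(1)}$. Let $\zeta$ be a cutoff, smooth at
scale $\beta$, that vanishes on $\{d\le\beta\}$ and equals $1$ on $\{d\ge2\beta\}$. Shift
time so that it runs from $0$ to $T$. Let $u_t$ solve \eqref{e:lin} from a unit mass at
$y$, interpolated affinely. Let $v_t=\zeta\,p^D_{T-t}(x,\cdot)$ and
$I(t)=\langle u_t,v_t\rangle$. We have $u_t\le C/h$ for $t\ge h$, and
$\int_h^T\|\nabla u_t\|_2^2dt\le C/h$. By H\"older continuity up to the boundary, up to an
error $O(h^c)$, $I(t)$ equals $p^D_T(x,y)$ on $[h,2h]$ and $P_T(x,y)$ on $[T-2h,T-h]$.

Let $\Pi$ be the solution operator from $t$ to $t+\delta$. For $h\le t\le T-h-\delta$,
\begin{equation}\label{e:I}
I(t+\delta)-I(t)=\langle u_t,(\Pi^*-1)v_{t+\delta}\rangle+\langle u_t,v_{t+\delta}-v_t\rangle .
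\end{equation}
Call a term \emph{admissible} if it is at most
$\delta^{1+c}h^{-C}(\|\nabla u_t\|_2+Y)$ with $Y\prec1$. The second term of \eqref{e:I} is
$\delta\int\nabla(\zeta u_t)\cdot A\nabla p^D_{T-t}(x,\cdot)+O(\delta^2h^{-C})$. The layer
$\{d\le2\beta\}$ has area $O(\beta)$, and $\|u_t\nabla\zeta\|_2\le C\|\nabla u_t\|_2$ by
the Poincar\'e inequality there. So up to an admissible error this term is
$\delta\int\nabla u_t\cdot A\nabla v_t$.

In the first term we replace $\Pi$ by $q=\E\Pi$. By Lemmas \ref{l:slope}, \ref{l:stab} and
\ref{l:self} this costs $\prec N^{-c_0}h^{-C}$ if $c_0$ is small, and so do the
interpolation errors. Both are admissible. The kernel $q$ is symmetric, by reversibility,
and killing is negligible on the support of $v$. Dropping time indices, we are left with
\[
-\frac12\iint q(z,z+z')\,(u(z+z')-u(z))\,(v(z+z')-v(z))\,dz\,dz'.
\]
Near the support of $v$, \eqref{e:local} and Lemma \ref{l:nash} give
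$|q(z,z+z')-p^{\xi_z}_\delta(z')|\le C\delta^{c-1}e^{-c|z'|/\sqrt\delta}$. Write
$u(z+z')-u(z)=\int_0^1z'\cdot\nabla u(z+rz')\,dr$, and take $z+rz'$ as the new variable.
Over distances of order $\sqrt\delta$, both $A$ and $\nabla v$ vary by at most
$\delta^ch^{-C}$. Since $p^\xi_\delta$ has covariance $2\delta A(\xi)$, the last display
equals $-\delta\int\nabla u\cdot A\nabla v$ up to an admissible error.

Thus \eqref{e:I} is admissible. Integrate it in $t$ and divide by $\delta$. The averages of
$I$ over $[h,h+\delta]$ and $[T-h-\delta,T-h]$ then differ by $\prec\delta^ch^{-C}$. This
is a negative power of $N$ when $c_1$ is small.
\end{proof}

\subsection{Decomposition into scales}
We construct $X_k$ from the noise in \eqref{e:lang}, rescaled by $N$. We also put
\[
\psi^\xi_{R,L}(x)=\sqrt2\int_{R^2}^{L^2}\int p_s^\xi(y-x)\,B(ds,dy),\qquad
\text{so that}\quad\Var\psi^\xi_{R,L}(x)=g(\xi)\log\frac LR .
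\]

\begin{theorem}\label{t:dec}
For $3\le R\le L$,
\begin{equation}\label{e:dec1}
\chi^\xi_L(x)-\psi^\xi_{R,L}(x)-\chi^\xi_R(x)\prec R^{-c}.
\end{equation}
If $L=Ne^{-K}$, $d(x/N)\ge e^{-K/2}$ and $\xi=\xi_{x'/N}$ with $|x'-x|\le L$, then
\begin{equation}\label{e:dec2}
\phi(x)-\mu(x)-X_K(x/N)-\chi^\xi_L(x)\prec e^{-cK}.
\end{equation}
In each formula, the two fields that are subtracted last are independent.
\end{theorem}
\begin{proof}
We have $\chi_R^\xi(x)=\I_{[0,R^2]}(\tilde P(x,\cdot))$, where $\tilde P$ is the torus
kernel of the reference process. By \eqref{e:eq}, its environment is within
$\prec R^{-c}$ of $V''(\eta^\xi)$ on $[-R^2+R,0]\times Q_{R\log R}(x)$. Windings around the
torus are negligible by Lemma \ref{l:nash}. So Lemma \ref{l:stab} and \eqref{e:bdg} give
\[
\chi_R^\xi(x)-\I_{[0,R^2]}(P^\xi(x,\cdot))\prec R^{-c}.
\]
Subtract this for $R$ and for $L$, and apply Lemma \ref{l:lclt} on $[R^2,L^2]$. This proves
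\eqref{e:dec1}.

For \eqref{e:dec2}, split \eqref{e:co} at $s=L^2$. By Lemmas \ref{l:slope} and \ref{l:eq},
the environment of $\phi$ is within $\prec e^{-cK}$ of $V''(\eta^\xi)$ on
$[-L^2,0]\times Q_{KL}(x)$; powers of $n$ are absorbed because $K=n^\theta$. By the same
argument as above, the part $s\le L^2$ is within $\prec e^{-cK}$ of $\chi^\xi_L(x)$. The
part $s\ge L^2$ is within $\prec N^{-c}$ of $X_K(x/N)$, by Lemma \ref{l:macro},
\eqref{e:killed} and \eqref{e:bdg}. Independence holds because the time intervals are
disjoint.
\end{proof}

\section{Right tail of the fine field}\label{s:tail}

In this section $\chi^\xi$ and $\psi^\xi$ are divided by $\sqrt{g(\xi)}$, and we usually
omit $\xi$. All scales are large, and we write $r=\log R$, $\ell=\log L$ and
$w=(\log\ell)^2$. Let $\square_R$ be a lattice square with $\lfloor R/r^{20}\rfloor$ sites
per side, and put
\[
T_R(v)=\frac{R^2}{|\square_R|}\,e^{2v}\,\PP\Big(\max_{\square_R}\chi_R>2r+v\Big).
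\]

\begin{theorem}\label{t:tail}
There is a bounded continuous function $\kappa>0$ such that, uniformly in $\xi$ and in
$v\le\ell^{1/4}$,
\[
\ell^{3/2}T_L(v)=\big(\kappa(\xi)+O(\ell^{-c})\big)\big(v_++O(w)\big).
\]
\end{theorem}

\subsection{Preliminaries}

\begin{lemma}\label{l:mom}
For $0\le\lambda\le3$, all $\xi,\xi'$ and $|x-y|\ge R/r^{21}$,
\begin{equation}\label{e:mom}
\E e^{\lambda\chi_R(x)}\le CR^{\lambda^2/2},\qquad
\E e^{2\chi^\xi_R(x)+2\chi^{\xi'}_R(y)}\le r^CR^4 .
\end{equation}
Moreover, $T_R(v)\le Cr^{-1/2}$ for $v\le r$, and $T_R(v)\le Ce^{-\min(v^2/r,v)/2}$ for
$v\ge0$.
\end{lemma}
\begin{proof}
The Clark-Ocone integral for $\chi_R(x)$ has quadratic variation at most $Cr$, so
$\E e^{\lambda\chi_R(x)}\le R^{C\lambda^2}$ for all $\lambda$. Apply \eqref{e:dec1} between
$\sqrt R$ and $R$. The error exceeds $R^{-c}$ with probability at most $Ce^{-R^c}$, and by
Cauchy-Schwarz this event is negligible. Therefore
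\[
\E e^{\lambda\chi_R(x)}\le(1+CR^{-c})R^{\lambda^2/4}\,\E e^{\lambda\chi_{\sqrt R}(x)},
\]
and iteration gives the first bound. For the second, apply \eqref{e:dec1} between
$R/r^{24}$ and $R$. The two fine fields at the smaller scale are independent, and the
Gaussian parts have variance $O(\log r)$.

A centered Gaussian $G$ of variance $r/2$ satisfies $\PP(G>t)\le Cr^{-1/2}e^{r-2t}$ for all
$t$. Apply this to $\psi_{\sqrt R,R}(x)$ given $\chi_{\sqrt R}(x)$, use \eqref{e:mom}, and
sum over $x\in\square_R$. This gives the first bound on $T_R$. The second follows from
Markov's inequality with $\lambda=2+\min(v/r,1)$.
\end{proof}

\subsection{A single renormalization step}

\begin{lemma}\label{l:step}
Let $\ell^{1/16}\le r\le\ell^{1/4}$, $m=\ell-r$ and $\eps=2/r$. For a standard Brownian
motion $\beta$ put
\[
H_a(v)=\E\big[T_R(v+\beta_m);\ v+\beta_j\ge a\text{ for all }j\le m\big].
\]
Then for $v\le\ell$,
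\[
(1-C/r)H_w(v+\eps)-C\ell^{-10}\le T_L(v)\le(1+C/r)H_{-w}(v-\eps)+C\ell^{-10}.
\]
\end{lemma}
\begin{proof}
Events of probability at most $C\ell^{-50}e^{-2v}$ may be neglected. Let
$Y_j=\psi_{Le^{-j},L}$ for $j\le m$. For each $x$ this is a standard Brownian motion in
$j$, and for $|x-y|\le CL$ a direct computation gives
\begin{equation}\label{e:cov}
\begin{gathered}
\Cov(Y_j(x),Y_{j'}(y))=\min\Big(j,j',\log\frac L{|x-y|}\Big)+O(1),\\
\E|Y_j(x)-Y_j(y)|^2\le Ce^{2j}|x-y|^2/L^2.
\end{gathered}
\end{equation}
For a translate $b$ of $\square_R$ with corner $x_b$, let $M_b=Y_m(x_b)+\max_b\chi_R$.
Differences of $Y_m$ within $b$ have variance at most $Cr^{-40}$. By \eqref{e:dec1} and a
union bound, outside an event of probability $Ce^{-3\ell}$ we have
$|\max_b\chi_L-M_b|\le\eps$ for all $b$ that meet $\square_L$. Define
\[
E_b(v,a)=\{M_b>2\ell+v,\ Y_j(x_b)\le2j+v-a\text{ for all }j\le m\}.
\]
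Condition on $Y$ and tilt by $e^{2Y_m(x_b)-2m}$. This makes $2j-Y_j(x_b)$ a Brownian motion
and gives the identity
\begin{equation}\label{e:first}
\PP(E_b(v,a))=|\square_R|L^{-2}e^{-2v}H_a(v).
\end{equation}

For the upper bound, cover $\square_L$ by at most $(1+1/r)|\square_L|/|\square_R|$
translates $b$. By Lemma \ref{l:barrier}, the barrier in $E_b(v-\eps,-w)$ holds for all
$b$, except with probability $C\ell^2e^{-2v-2w}$. Now sum \eqref{e:first}.

For the lower bound, place at least $(1-C/r)|\square_L|/|\square_R|$ translates inside
$\square_L$, at mutual distance at least $R/r^{21}$. Write $v'=v+\eps$ and
$E_b=E_b(v',w)$. By Bonferroni's inequality and \eqref{e:first}, it suffices to show that
$\sum_{b\ne b'}\PP(E_b\cap E_{b'})$ is negligible. Let
$j=\min(m,\log(L/|x_b-x_{b'}|))$. On $E_b\cap E_{b'}$,
\[
(M_b-2\ell-v')+(M_{b'}-2\ell-v')+(2j+v'-w-Y_j(x_b))\ge0 .
\]
Take the exponential moment of twice the left side. By \eqref{e:cov}, the variable
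$Y_m(x_b)+Y_m(x_{b'})-Y_j(x_b)$ has variance $2m-j+O(1)$. With \eqref{e:mom} we obtain
\[
\PP(E_b\cap E_{b'})\le r^C|\square_R|^2R^4e^{4m-2j}e^{-8\ell+4j-2v-2w}
\le\frac{r^C|\square_R|^2}{L^2|x_b-x_{b'}|^2}\,e^{-2v-2w}.
\]
The sum over pairs is at most $\ell^Ce^{-2v-2w}$, which is negligible.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{t:tail}]
\emph{Step 1: Convergence.}
Let $\gamma_R=\int_0^\infty zT_R(z)\,dz$, and take $R,L$ as in Lemma \ref{l:step}. Splitting
at $z=r^{1/4}$ and using Lemma \ref{l:mom}, we get
$\int_{-w}^\infty T_R\le Cr^{-1/4}(1+\gamma_R)$. Hence, for $a=\pm w$,
\[
\int_a^r(z-a)T_R(z)\,dz=\gamma_R+O\big(r^{-1/5}(1+\gamma_R)\big).
\]
Brownian motion killed at $0$ has transition density
$\sqrt{2/(\pi m)}\,e^{-(x^2+y^2)/2m}\sinh(xy/m)$. For $0<x\le2\ell^{0.6}$ and $0<y\le2r$
this equals $\sqrt{2/\pi}\,\ell^{-3/2}xy\,e^{-x^2/2\ell}(1+O(\ell^{-1/4}))$. Endpoints
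$z>r$ contribute at most $Ce^{-r/2}$ to $H_a$. So for $v\le\ell^{0.6}$, Lemma \ref{l:step}
gives
\begin{equation}\label{e:rec}
\ell^{3/2}T_L(v)=\sqrt{2/\pi}\,\big(\gamma_R+O(r^{-1/5}(1+\gamma_R))\big)
\big(v_++O(w)\big)e^{-v_+^2/2\ell}+O(\ell^{-8}).
\end{equation}
Multiply by $v\ell^{-3/2}$ and integrate over $v\ge0$, using Lemma \ref{l:mom} for
$v>\ell^{0.6}$. Since $\int_0^\infty v^2e^{-v^2/2\ell}dv=\sqrt{\pi/2}\,\ell^{3/2}$,
\[
\gamma_L=\gamma_R+O\big(r^{-1/5}(1+\gamma_R)\big)\qquad\text{whenever }r^4\le\ell\le r^{16}.
\]
Along $r_{i+1}=r_i^4$ the errors are summable, and every large $\ell$ lies in some interval
$[r_i^4,r_i^{16}]$. Thus $\gamma_L=\gamma+O(\ell^{-c})$ for a bounded function
$\gamma(\xi)\ge0$, uniformly in $\xi$. Each $\gamma_R$ is continuous in $\xi$, because
$\chi_R^\xi$ is and has bounded exponential moments. So $\kappa=\sqrt{2/\pi}\,\gamma$ is
continuous, and \eqref{e:rec} gives the stated formula.

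\emph{Step 2: Positivity.}
Suppose that $\kappa(\xi)=0$. Use the formula with $v=-(\frac34+\delta)\log\ell$ for a small
$\delta>0$. A union bound over translates of $\square_L$ gives
\begin{equation}\label{e:low}
\PP\Big(\max_{Q_L(0)}\chi_L>m_L-\delta\log\ell\Big)\le Cw\ell^{2\delta-c}\to0 .
\end{equation}
Choose scales $R_{i+1}=R_i^2$ that end at $L$, with $\log R_0\asymp\sqrt{\log\ell}$. Let
$\psi=\psi_{R_0,L}$, and let $x^*$ be its maximizer on the grid
$\lceil R_0\rceil\Z^2\cap Q_L(0)$. By \cite[Theorem 1.2]{DRZ}, a Gaussian field on a lattice
square of side $M$ with covariance $\log M-\log_+|x-y|+O(1)$ has maximum $m_M+O_P(1)$. So
by \eqref{e:cov}, $\psi(x^*)=m_{L/R_0}+O_P(1)$.

Let $\Delta_i$ be the error in \eqref{e:dec1} between $R_i$ and $R_{i+1}$. It is independent
of $\psi_{R_{i+1},L}$. By Markov's inequality and Cauchy-Schwarz, the expected number of
grid points with $\psi(x)\ge2\log(L/R_0)-\log\ell$ and $|\Delta_i(x)|>2^{-i}$ is at most
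\[
C\ell^2\,\E\big[e^{2\psi_{R_0,R_{i+1}}(0)};|\Delta_i(0)|>2^{-i}\big]\le C\ell^2R_i^Ce^{-R_i^c}.
\]
The sum over $i$ tends to zero. Also, $\chi_{R_0}$ is independent of $x^*$, so
$\chi_{R_0}(x^*)=O_P(\sqrt{\log R_0})$. Altogether
$\chi_L(x^*)\ge m_L-O_P(\sqrt{\log\ell})$, which contradicts \eqref{e:low}.
\end{proof}

\section{The law of the maximum}\label{s:law}

From now on the fine field is again unnormalized, and
\[
L=Ne^{-K},\quad k_0=(\log n)^{5/4},\quad k_1=(\log n)^{3/2},\quad w=(\log n)^2,\quad
u_+=2\sqrt{g_*}\,n,\quad u_-=u_+-k_0 .
\]

\subsection{Preliminaries}

\begin{lemma}\label{l:bdry}
With probability tending to one, $\phi(x)-\mu(x)<u_-$ for all $x$ with
$d(x/N)\le e^{-k_1/2}$.
\end{lemma}
\begin{proof}
Consider the quadratic variation of \eqref{e:co}. By \eqref{e:local}, the times
$e^{2k_0}\le s\le d_N(x)^2e^{-2k_0}$ contribute at most $g_*\log d_N(x)$ plus a term
$\prec e^{-ck_0}$. The other times contribute at most $Ck_0$, by \eqref{e:killed}. So with
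probability $1-O(N^{-3})$ the total is at most $g_*\log d_N(x)+Ck_0$. Use the exponential
martingale with parameter $2/\sqrt{g_*}$. The probability that this bound holds and that
$\phi(x)-\mu(x)\ge u_-$ is at most $N^{-4}d_N(x)^2e^{Ck_0}\le N^{-2}e^{Ck_0-k_1}$. Now sum
over $x$.
\end{proof}

We turn to the coarse field, which has independent increments in $k$. By \eqref{e:cont} and
the continuum form of \eqref{e:killed},
\begin{equation}\label{e:varX}
\begin{gathered}
\Var X_k(x)=g_x\big(k+\log d(x)\big)_++O(1),\qquad\Var X_k(x)\le C(e^kd(x))^\alpha,\\
\E|X_k(x)-X_{k'}(x')|^2\le C\big(|k-k'|+e^{2k}|x-x'|^2\big).
\end{gathered}
\end{equation}
Since $g_x$ is H\"older continuous, Lemma \ref{l:barrier} applies to $X_k(x)/\sqrt{g_x}$.
The oscillation of this field on a square of side $e^{-k}$ has a uniformly sub-Gaussian
tail. Tilting also gives
\begin{equation}\label{e:EZ}
\E(W_K+Z_K)(dx)\le CK\,(d(x)\vee e^{-K})^2dx .
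\end{equation}

We need the following result on critical chaos \cite[Section 5]{DRSV}. If $A_x$ is constant,
then for each nonempty open $O$ with $\bar O\subset D$, in probability,
\begin{equation}\label{e:drsv}
Z_k(O)\to Z(O)\in(0,\infty),\qquad\text{and}\qquad W_k(O)=O_P(k^{-1/2}).
\end{equation}
That paper treats the Laplacian, to which we reduce by a linear map. It normalizes by
$\Var X_k/g$, which differs from $k$ by a locally uniformly convergent function. It also
omits the positive part of $\rho_k$, which changes the mass by $O_P(\log k)W_k(O)$ by Lemma
\ref{l:barrier}. None of this affects \eqref{e:drsv}.

\begin{lemma}\label{l:loc}
There is $C_0$, independent of $\theta$, with the following property. Let
$C_0\log K\le k\le k_1$, and let $S\subset D$ be a square of side $e^{-k}$ at distance at
least $e^{-k}$ from $\partial D$. Put $J=K-k$, $Y_j(x)=(X_{k+j}(x)-X_k(x))/\sqrt{g_x}$ and
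\[
W^S=\frac1{|S|}\int_Se^{2Y_J-2J}dx,\qquad Z^S=\frac1{|S|}\int_S(2J-Y_J)_+e^{2Y_J-2J}dx .
\]
There is an event $G_S$, determined by $Y$, with $\PP(G_S)\ge1-e^{-w}$ for large $N$, such
that
\[
\E[W^S;G_S]\le Cw/\sqrt K,\qquad\E[Z^S;G_S]\le Cw .
\]
Moreover $1/Z^S=O_P(1)$, uniformly in $k$ and $S$.
\end{lemma}
\begin{proof}
Let $G_S$ be the event that $Y_j\le2j+w$ on $S$ for all $j\le J$, and apply Lemma
\ref{l:barrier}. We have $\Var Y_j(x)=j+O(1)$. So under the tilt by $e^{2Y_J(x)}$, the
process $2j-Y_j(x)$ is within $O(1)$ of a Brownian motion run to time $J+O(1)$. The two
expectation bounds follow from the reflection principle and optional stopping.

Let $\xi$ be the slope at the center of $S$. Let $O$ be the largest ellipse in $S$ that is
homothetic to the image of the unit disc under $A(\xi)^{1/2}$, and let $O'$ be the
concentric ellipse of half the size. Let $X'$ be the field \eqref{e:X} for the domain $O$
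and the constant matrix $A(\xi)$. We compare $Y_J$ with $X'_K/\sqrt{g(\xi)}$ on $O'$. By
\eqref{e:cont}, the scales between $e^{-k-j-1}$ and $e^{-k-j}$ contribute a variance of at
most $C(e^{-cj}+e^{-ck})$ to the difference. By \eqref{e:varX} and Dudley's bound, the
supremum of this contribution has mean at most $C\sqrt{1+j}\,(e^{-c'j}+e^{-c'k})$. The
remaining term $X'_k$ has a supremum of bounded mean. So if $C_0$ is large, the difference
is $O_P(1)$ uniformly on $O'$. After an affine change of variables, $X'_K/\sqrt{g(\xi)}$ is
the field of the Laplacian on the unit disc, at index $J+O(1)$. The last claim now follows
from \eqref{e:drsv}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $z(x)=u/\sqrt{g_x}-2n$ and $\omega(x)=\kappa(\xi_x)n^{-3/2}e^{-2z(x)}$. Then
$\Lambda:=\Lambda_N(u)=\int\omega\,dZ_K$.

\emph{Step 1: The range of $u$.}
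By \eqref{e:EZ}, $\E\Lambda_N(u_+)\le CKn^{-3/2}\to0$. Next, take $k=C_1\log n$ with $C_1$
large, and a square $S$ as in Lemma \ref{l:loc} within distance $Ce^{-k}$ of a softest
point. On $S$ we have $g_*-g_x\le1/n$, and $|X_k|\le k\sqrt{g_x}$ with high probability.
Then $Z_K(S)\ge e^{-6k}Z^S$. So $\Lambda_N(u_+-C\log n)\to\infty$ in probability if $C$ is
large. The tightness claim thus follows from \eqref{e:main}. By monotonicity, it suffices
to prove \eqref{e:main} for $u\in[u_-,u_+]$. All estimates below are uniform in this range,
where $z\ge-Ck_0$.

\emph{Step 2: The measure $W_K$ is negligible against $Z_K$.}
Let $U_0=\{d\le e^{-k_1/2}\}\cup\{z\ge w-1\}$. By \eqref{e:EZ},
\begin{equation}\label{e:U0}
\E\int_{U_0}e^{-2z}\,d(W_K+Z_K)\le CK(e^{Ck_0-k_1}+e^{-2w})\to0 .
\end{equation}
We claim that
\begin{equation}\label{e:key}
w^2\int_D\omega\,dW_K=o_P(1)(1+\Lambda).
\end{equation}
A first moment bound is not enough here, since $\Lambda$ can be much smaller than its mean.
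Instead we condition on $X_{k_1}$. Let $U$ be the union of the squares $S$ of the grid
$e^{-k_1}\Z^2$ that meet $D\setminus U_0$. Put $I_S=\int_S\omega\,dW_{k_1}$ and
$I=\sum_SI_S$. With high probability, all the events $G_S$ hold, $\rho_{k_1}\ge-w$
everywhere, and $X_{k_1}/\sqrt{g_x}$ oscillates by at most $C\sqrt{k_1}=o(\log n)$ on each
$S$. In that case
\[
\int_U\omega\,dW_K\le n^{o(1)}\sum_SI_SW^S,\qquad
\int_U\omega\,(dZ_K+w\,dW_K)\ge n^{-o(1)}\sum_SI_SZ^S .
\]
The weights $I_S$ are independent of the triples $(W^S,Z^S,G_S)$. By Lemma \ref{l:loc} and
Markov's inequality, with high probability $\sum I_SW^S\le w^2K^{-1/2}I$, and the squares
with $Z^S\ge1/w$ carry at least half of $I$. As $K=n^\theta$, it follows that
$\int_U\omega\,dW_K\le n^{-\theta/3}\Lambda$ with high probability. With \eqref{e:U0} this
proves \eqref{e:key}.

\emph{Step 3: Conditional intensities.}
Tile $\Z^2$ by translates $b$ of $\square_L$, and keep those whose rescaling $b/N$ meets
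$\{d\ge e^{-k_1/2}\}$. Let $x_b$ be a corner of $b/N$, and put
\[
M_b=X_K(x_b)+\max_b\chi_L^{\xi_{x_b}},\qquad p_b=\PP(M_b>u\mid X_K),\qquad
v_b=z(x_b)+\rho_K(x_b).
\]
By \eqref{e:dec2}, \eqref{e:varX} and Lemma \ref{l:barrier}, the following hold for all $b$
with high probability: $|\max_b(\phi-\mu)-M_b|\le1/n$; the oscillations of $\rho_K$ and $z$
within distance $2e^{-K}n^{-20}$ of $x_b$ are at most $1/n$; and $|\rho_K|\le CK$. By the
definition of $T_L$,
\[
p_b=|\square_L|L^{-2}e^{-2v_b}T_L(v_b)=(1+o(1))\,e^{-2z(x_b)}\,T_L(v_b)\,W_K(b/N).
\]
Since $T_L\le C$, \eqref{e:U0} shows that the boxes with $z(x_b)>w$ contribute $o_P(1)$ to
$\sum p_b$ and to $\Lambda$. The other boxes have $v_b\le CK$, so Theorem \ref{t:tail} gives
\[
p_b=(1+o(1))\int_{b/N}\omega\,\big(dZ_K+O(w)\,dW_K\big).
\]
Call $b$ \emph{good} if $z(x_b)\le w$ and $v_b\ge w^2$. By \eqref{e:U0} and \eqref{e:key},
\begin{equation}\label{e:sum}
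\sum_{b\text{ good}}p_b=\Lambda+o_P(1)(1+\Lambda),\qquad
\sum_{b\text{ not good}}p_b=o_P(1)(1+\Lambda).
\end{equation}
Good boxes satisfy $n^{-C}e^{-2v_b}\le p_b\le Ce^{-2v_b}\le Ce^{-2w^2}$. The argument
applies equally to a periodic array of translates of $\square_L$ separated by gaps of width
$\lceil L/(\log L)^{21}\rceil$. One only replaces $b/N$ by the rescaled period cell, whose
area is larger by a factor $1+o(1)$.

\emph{Step 4: Poisson approximation.}
For the tiling, positive association of the fine fields and \eqref{e:sum} give
\[
\PP\big(\max_bM_b\le u\mid X_K\big)\ge\prod_b(1-p_b)\ge e^{-\Lambda}-o_P(1).
\]
For the opposite bound we use the good boxes of the separated array. Given $X_K$, each
event $\{M_b>u\}$ is independent of the family of all the others, apart from at most $n^C$
neighbours. For two distinct good boxes, \eqref{e:mom} gives
\[
p_{bb'}:=\PP(M_b>u,\,M_{b'}>u\mid X_K)\le n^Ce^{-2v_b-2v_{b'}}\le n^Ce^{-2w^2}p_b .
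\]
The Chen-Stein bound \cite[Theorem 1]{AGG} states that the probability that none of the
events occurs differs from $\exp(-\sum p_b)$ by at most
$(\sum p_bp_{b'}+\sum_{b\ne b'}p_{bb'})/\sum p_b$, where the sums in the numerator run over
neighbouring pairs. Here this is at most $n^Ce^{-2w^2}$. So the conditional probability
that all these $M_b$ are at most $u$ is $e^{-\Lambda}+o_P(1)$.

Apply the first bound at $u-1/n$ and the second at $u+1/n$. These shifts change $\Lambda$
by a factor $1+o(1)$. Together with Lemma \ref{l:bdry}, this proves \eqref{e:main}.
\end{proof}

\section{Proofs of the three limit laws}\label{s:three}

We keep the notation of Section \ref{s:law}. For $u=\sqrt{g_*}(m_N+y)$ with
$|y|\le2\log n$,
\begin{equation}\label{e:omega}
c\,e^{-2y-Cn(g_*-g_x)}\le\omega(x)\le Ce^{-2y-cn(g_*-g_x)} .
\end{equation}

\subsection{Affine data}
\begin{proof}[Proof of Theorem \ref{t:laws}(a)]
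Here $\Lambda_N(u)=\kappa(\xi)e^{-2y}Z_K(D)$. In view of \eqref{e:drsv}, we need only show
that no mass escapes to the boundary. Let $a\ge1$, and let $G_a$ be the event that
$\rho_j(x)\ge-a-\log(1+j)$ for all $j$ and $x$. By Lemma \ref{l:barrier},
$\PP(G_a)\ge1-Ce^{-2a}$.

Fix $x$, and put $\Sigma_j=\Var X_j(x)/g_*$ and $a'=C(a+\log_+(1/d(x)))$. Under the tilt by
$e^{2X_k(x)/\sqrt{g_*}}$ we have $\rho_j(x)=\beta_{\Sigma_j}+2(j-\Sigma_j)$ for $j\le k$,
with $\beta$ a Brownian motion. Let $\tau$ be the first time that
$\beta_t<-a'-\log(1+t)$. By \eqref{e:varX}, $G_a$ forces $\tau\ge\Sigma_k$. The reflection
principle gives $\PP(\tau>t)\le(a'+\log(1+t))/\sqrt t$, and so
\[
\E(\beta_{\Sigma_k\wedge\tau})_+=\E(\beta_{\Sigma_k\wedge\tau})_-
\le a'+\E\log(1+\tau)\le Ca'.
\]
Hence $\E[Z_k(dx);G_a]\le C(a+\log_+(1/d(x)))\,dx$ for all $k$. This density is integrable,
which proves the claim.
\end{proof}

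\subsection{A softest point in the interior}
\begin{proof}[Proof of Theorem \ref{t:laws}(b)]
Take $\theta\le1/(3C_0)$ and $k=\frac12\log n$. The variable $G=X_k(x_0)/\sqrt{g_*}$ is a
centered Gaussian of variance $k+O(1)$. For fixed $\gamma>0$ we claim that
\begin{equation}\label{e:int}
\log\int_De^{-\gamma n|x-x_0|^2}Z_K(dx)=2G-4k+O_P(\log\log n).
\end{equation}
Let $S$ be the square of side $e^{-k}=n^{-1/2}$ centered at $x_0$. On $S$ we have
$X_k/\sqrt{g_x}=G+O_P(1)$, and $\rho_k\ge0$ with high probability. So
$Z_K(S)\ge e^{2G-4k-O_P(1)}Z^S$, and Lemma \ref{l:loc} gives the lower bound.

For the upper bound let $k'=k-\log\log n$, and let $S'$ be the concentric square of side
$e^{-k'}$. By \eqref{e:EZ}, the complement of $S'$ contributes at most $CKe^{-cw}$ in mean.
Also
\[
Z_K(S')\le e^{2X_{k'}(x_0)/\sqrt{g_*}-4k'+O_P(1)}\big(Z^{S'}+3kW^{S'}\big)
\]
with high probability, and $X_k(x_0)-X_{k'}(x_0)$ has variance $O(\log\log n)$. Lemma
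\ref{l:loc} now gives \eqref{e:int}.

By \eqref{e:omega} and \eqref{e:int}, $\log\Lambda_N(u)=2(G-\log n-y)+O_P(\log\log n)$. For
$y=-\log n+t\sqrt k$ with $t$ fixed, it follows that
$\E e^{-\Lambda_N(u)}=\PP(G\le t\sqrt k)+o(1)$. Theorem \ref{t:main} completes the proof.
\end{proof}

\subsection{A softest point on the boundary}
Now the relevant region is a strip made of about $\sqrt n$ nearly independent squares of
side $1/n$. We prove a weak law of large numbers for their masses. These are heavy-tailed,
and their truncated mean produces the triple logarithm in $b_N$.

\begin{proof}[Proof of Theorem \ref{t:laws}(c)]
Let $\theta<1/40$ and $y=-\frac74\log n+\frac12\log\log n+y'$, with $y'$ in a bounded set.
Put
\[
U=\{x\colon n^{-1-\theta}\le d(x)\le n^{-1+\theta},\ |x-x_0|\le n^{-1/2+\theta}\}.
\]
By \eqref{e:EZ} and \eqref{e:omega}, $D\setminus U$ contributes $O(Kn^{-3\theta})=o(1)$ to
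$\E\Lambda_N(u)$.

\emph{Step 1: Truncation.}
Let $k=(1-2\theta)\log n$ and $J=K-k$. Define $Y_j(x)$ as $(X_{k+j}(x)-X_k(x))/\sqrt{g_x}$,
but with the kernel in \eqref{e:X} smoothly cut off at distance $n^{-1+3\theta}$ from $x$.
The discarded part has variance at most $Ce^{-cn^\theta}$, and $X_k$ has variance at most
$Cn^{-\alpha\theta}$ on $U$. So Dudley's bound gives $\sup_U|X_K/\sqrt{g_x}-Y_J|=o_P(1)$.
By \eqref{e:varX}, the variance $\Sigma_j(x)=\Var Y_j(x)$ satisfies
\[
j-3\theta\log n-C\le\Sigma_j(x)\le j+C,\qquad e^{2\Sigma_J(x)-2K}\asymp d(x)^2
\qquad(x\in U).
\]
Let $\nu(dx)=\mathbf 1_U\,\omega\,e^{2\Sigma_J-2K}dx$. By \eqref{e:omega}, its density is at
most $Cn^{3/2}$, and
\begin{equation}\label{e:nu}
\nu(U)\asymp e^{-2y}n^{-7/2}=e^{-2y'}/\log n,
\end{equation}
with constants that do not depend on $\theta$ once $N$ is large. For
$a=a_\pm:=(\frac14\pm9\theta)\log n$ define
\[
F_a(x)=(a+2\Sigma_J-Y_J)\,e^{2Y_J-2\Sigma_J}\,
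\mathbf 1\{Y_j\le a+2\Sigma_j\text{ for all }j\le J\}.
\]
Tilting and optional stopping give $\E F_a(x)=a$. Without the first factor, the expectation
would be at most $Ca/\sqrt K$. That factor differs from $\rho_K$ by $O(\log n)$, so
exchanging the two changes $\int F_a\,d\nu$ by $o_P(1)$. The set $U$ is covered by
$C\sqrt n$ squares of side $e^{-k}$. By Lemma \ref{l:barrier}, with high probability
$Y_j\le2j+\log(1+K)+(\frac14+\theta)\log n$ on $U$ for all $j$. The indicator in $F_{a_+}$
then equals one everywhere. Consequently
\begin{equation}\label{e:sand}
\int F_{a_-}d\nu-o_P(1)\le\Lambda_N(u)\le\int F_{a_+}d\nu+o_P(1).
\end{equation}

\emph{Step 2: The second moment.}
The variables $F_a(x)$ and $F_a(x')$ are independent if $|x-x'|>2n^{-1+3\theta}$. Otherwise
let $j=\min(J,\log_+(e^{-k}/|x-x'|))$, so that $\Cov(Y_J(x)-Y_j(x),Y_J(x'))\le C$. Bound the
product of the two indicators by $\exp(2(a+2\Sigma_j(x)-Y_j(x)))$. The resulting Gaussian
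integral gives $\E F_a(x)F_a(x')\le CK^2e^{2a+2j}$. The integral of $e^{2j}$ over these $x'$
is at most $Cn^{-2+6\theta}$. Hence
\[
\Var\int F_{a_-}d\nu\le C\,\nu(U)\,n^{3/2}K^2e^{2a_-}n^{-2+6\theta}\le Cn^{-10\theta}.
\]

\emph{Step 3: Conclusion.}
The lower bound in \eqref{e:sand} is therefore $a_-\nu(U)+o_P(1)$. The two integrals there
are ordered, and their means differ by $18\theta\,\nu(U)\log n=O(\theta)$. Put
$\gamma_N=\frac14\nu(U)\log n$, evaluated at $y'=0$. Then $\gamma_N\asymp1$ by
\eqref{e:nu}, and a general $y'$ multiplies $\nu(U)$ by $e^{-2y'}(1+o(1))$. Theorem
\ref{t:main} gives
\[
\PP(M_N\le u)=\exp(-\gamma_Ne^{-2y'})+O(\theta)+o(1).
\]
Let $\sqrt{g_*}\,b_N$ be the $e^{-1}$-quantile of $M_N$, which does not depend on $\theta$.
For small $\theta$ the last display shows that $b_N$ corresponds to a bounded $y'$ with
$\gamma_Ne^{-2y'}=1+O(\theta)+o(1)$. So $b_N$ has the stated form, and letting $\theta\to0$
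gives the Gumbel limit.
\end{proof}

\subsection{The examples}
\begin{proof}[Proof of Theorem \ref{t:ex}]
Perturb the Gaussian gradient measure on a torus by the weight
$\prod_x(1+\mathcal K(\nabla\phi(x)))$. By the main abstract theorem of
\cite[Chapter 2]{ABKM}, the free energy per site is a $C^\infty$ function of $\mathcal K$
near $0$, in a weighted space that contains $C^3_b(\R^2)$. Each derivative is bounded
uniformly along a sequence of tori. Apply this to
$\mathcal K(z)=\exp(-\lambda\sum_i\cos(z_i+\xi_i))-1$ and expand in $\lambda$. Under the
Gaussian measure the variance of $\nabla_i\phi$ tends to $1/2$. We conclude that $\sigma$
is smooth and that, in $C^6$,
\[
\sigma(\xi)=\mathrm{const}+\tfrac12|\xi|^2+\lambda e^{-1/4}(\cos\xi_1+\cos\xi_2)+O(\lambda^2).
\]
Hence $2\pi g(\xi)=1+\frac\lambda2e^{-1/4}(\cos\xi_1+\cos\xi_2)+O(\lambda^2)$ in $C^4$. The
function $g$ is even. So for small $\lambda$ it has a nondegenerate local maximum at $0$,
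and $\nabla g(\pi/2,0)\ne0$.

By Schauder theory and the implicit function theorem,
$\bar u(x)=\xi\cdot x+\eps q(x)+O(\eps^2)$ in $C^3(\bar D)$. Here
$q=x_1x_2+c'(|x|^2-1)$, with $c'$ chosen so that $\operatorname{tr}(A(\xi)\nabla^2q)=0$. A
nonzero symmetric $2\times2$ matrix with this property is invertible. If $\xi=0$, then
$\bar u$ is even. So $\xi_0=0$ and $|\xi_x|\asymp\eps|x|$, which gives
$g_*-g_x\asymp|x|^2$. If $\xi=(\pi/2,0)$, then $(g_x-g(\xi))/\eps$ is $C^2$-close to a
nonzero linear function of $x$. Such a function has a unique maximizer $x_0$ on the closed
disc. It lies on the boundary, the normal derivative there is nonzero, and the maximum
along the circle is nondegenerate. This gives $g_*-g_x\asymp d(x)+|x-x_0|^2$.
\end{proof}

\end{document}
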